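\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inert}{\operatorname{Inert}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}

\title[The Monodromy Group of the Horseshoe Locus]
{On the Monodromy Group of the Horseshoe Locus \\
of Complex H\'{e}non Maps of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the monodromy group of the hyperbolic horseshoe locus of complex H\'enon maps in every degree $d\geq 20$. It is the group of inert automorphisms of the full $d$-shift. For prime $d\ge 20$, the monodromies and the shift therefore generate all automorphisms, as Hubbard conjectured for quadratic maps. The main step is to show that every inert automorphism is a product of automorphisms of the left and right one-sided shifts. The quadratic case itself is not settled here.
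\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a conjecture of John Hubbard on the monodromy of complex horseshoes. We consider the H\'enon maps
\[
H_{a,p}:\mathbb{C}^2\to\mathbb{C}^2:(x,y)\mapsto(p(x)-ay,\;x),
\]
where $a\neq0$ and $p$ is a monic centered polynomial of degree $d$.

Let $K_{a,p}$ be the set of points with bounded orbit. Let $\sigma$ be the shift on $\Sigma=\Sigma_d=\{0,\dots,d-1\}^{\Z}$. The \emph{horseshoe locus} consists of the parameters for which $K_{a,p}$ is uniformly hyperbolic and conjugate to $\Sigma_d$. We write $\mathcal{H}_d$ for the component containing the basepoint $(1,x^d-R^d)$, where $R>0$ is large. Continuing the coding of $K_{a,p}$ along loops gives the monodromy homomorphism
\[
\rho:\pi_1(\mathcal{H}_d)\to\Aut(\Sigma_d).
\]
We denote its image by $\Gamma_d$.

In one variable, Blanchard, Devaney and Keen \cite{BDK} proved that the monodromy of the shift locus of monic centered polynomials maps onto the automorphism group of the one-sided $d$-shift. Hubbard first conjectured that $\Gamma_2=\Aut(\Sigma_2)$ \cite{BS,Arai}. The conjecture is now stated as follows \cite{Cu}.

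\begin{conjecture}[Hubbard]
The group $\Aut(\Sigma_2)$ is generated by $\Gamma_2$ and $\sigma$.
\end{conjecture}

Arai \cite{Arai} computed the monodromy of four loops by rigorous numerics, and deduced that $\Gamma_2$ is infinite. Lipa \cite{Lipa} proposed a description of many more loops, which is studied in \cite{IR,Cu}. We know of no degree in which the group has been determined in the literature.

To describe it we need one invariant. The \emph{ray} $\{s':s'_i=s_i\text{ for }i<j\}$ is given mass $d^{-j}$. An automorphism maps rays to finite unions of rays, and it multiplies all masses by one constant. This is Krieger's dimension representation \cite{BLR}. Its kernel is the group $\Inert(\Sigma_d)$ of \emph{inert} automorphisms. Its image is generated by the primes dividing $d$.

\begin{theorem}\label{THM:main}
For every $d\geq20$ we have $\Gamma_d=\Inert(\Sigma_d)$. Hence $\Gamma_d$ is normal and $\Aut(\Sigma_d)/\Gamma_d\cong\Z^k$, where $k$ is the number of primes dividing $d$. If $d\geq20$ is prime, then
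\[
\Aut(\Sigma_d)=\Gamma_d\times\langle\sigma\rangle .
\]
\end{theorem}

The inclusion $\Gamma_d\subset\Inert(\Sigma_d)$ holds for all $d\geq2$. Our proof of the converse needs spare letters, and it does not cover $2\le d\le19$.

The converse follows from two theorems in symbolic dynamics.

\begin{definition}
Let $g$ be an involution of a subshift that changes only boundedly many coordinates near $0$, exchanges two disjoint clopen sets $U$ and $U'$ continuously, and fixes all other points. We call $g$ a \emph{swap} if, for $i\neq0$, the translate $g_i=\sigma^{-i}g\sigma^i$ commutes with $g$ and preserves $U$ and $U'$. A \emph{switch} is a swap that acts on $U\cup U'$ by one transposition of letters at the coordinate $0$.
\end{definition}

A position $i$ with $\sigma^ix\in U\cup U'$ is a \emph{site} of $x$. It carries the \emph{bit} $0$ or $1$ according as $\sigma^ix$ lies in $U$ or $U'$. The automorphism $\hat g=\prod_ig_i$ flips all bits, and we also call it a swap or a switch. Swaps are preserved by conjugacies, so they generate a normal subgroup $\cS$. Being involutions, the swaps of $\Sigma$ are inert.

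Let $\cG\subset\Aut(\Sigma)$ be generated by the automorphisms of the right one-sided shift and those of the left one-sided shift, both acting by their local rules.

\begin{theorem}\label{THM:onesided}
If $d\geq20$, then $\cS\subset\cG$.
\end{theorem}

\begin{theorem}\label{THM:fog}
If $d\geq20$, then $\Inert(\Sigma_d)=\cS$.
\end{theorem}

Swaps are a form of Nasu's simple automorphisms \cite{Nasu}, and they are close to Salo's gate lattices \cite{Salo2}. Theorem~\ref{THM:fog} is the finite order generation conjecture for these shifts. Wagoner \cite{W1} proved it after passing to powers of the shift, and it fails for some shifts of finite type \cite{KRW2}. As we know no published proof for full shifts, we give one.

Several ideas are borrowed. Controlled commutators are used as in \cite{Salo1}. The marker arguments descend from Krieger and from Boyle--Krieger \cite{BK}. Elementary operations on polynomial matrices come from \cite{KRW2,BW}, and their link with the $K$-theory of truncated polynomial rings is due to Wagoner \cite{W2}. The recent solution of the conjugacy problem for mixing shifts of finite type \cite{Dec} concerns the components of Wagoner's complex, whereas Theorem~\ref{THM:fog} concerns its fundamental group. We do not use \cite{Dec}.

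In Section~\ref{SEC:proofs} we deduce Theorem~\ref{THM:main} from the other two theorems. Section~\ref{SEC:swaps} contains two lemmas on swaps. Theorems~\ref{THM:onesided} and~\ref{THM:fog} are proved in Sections~\ref{SEC:onesided} and~\ref{SEC:inert}. The appendix proves an algebraic result needed in Section~\ref{SEC:inert}. No computer is used.

\section{Proof of the Main Theorem}\label{SEC:proofs}

An orbit of $H_{a,p}$ is a sequence with $x_{i+1}+ax_{i-1}=p(x_i)$. Put $p_0=x^d-R^d$. For $0<a\le1$, the map $H_{a,p_0}$ is a horseshoe, coded by the root of $p_0$ nearest to $x_i$.

\begin{proof}[Proof of Theorem~\ref{THM:main}]
We first show that $\cG\subset\Gamma_d$. Let $p$ lie in the shift locus. For small $a$, the set $K_{a,p}$ is hyperbolic and conjugate to the natural extension of $p$ on its Julia set. The conjugacy sends an orbit to the unique orbit of $p$ uniformly close to it \cite{HO2,FS}. This holds uniformly along a loop of polynomials based at $p_0$. The resulting loop of H\'enon maps thus has the same monodromy as the loop of polynomials. By \cite{BDK}, $\Gamma_d$ contains all automorphisms of the right one-sided shift.

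If $\lambda^{d-1}=a$, the sequence $x_{-i}/\lambda$ is an orbit for the parameters $1/a$ and $p(\lambda x)/(a\lambda)$. The loops above can be taken in $\{a>0\}$, where we choose $\lambda>0$. This transformation fixes the basepoint and reverses the coding. So $\Gamma_d$ contains $\cG$, and Theorems~\ref{THM:onesided} and~\ref{THM:fog} give $\Inert(\Sigma_d)\subset\Gamma_d$.

For the other inclusion, let $G^+$ be the forward Green function. On a compact set of escaping points and for large $n$, the function $d^nG^+$ is the logarithm of the modulus of a holomorphic function \cite{HO1}. Let $E$ be a compact open subset of $K_{a,p}\cap W^u$, where $W^u$ is an unstable manifold with its leaf topology. Separate $E$ from the rest of $K_{a,p}\cap W^u$ by finitely many curves in $W^u$. The flux
\[
\mathrm{fl}(E)=\frac1{2\pi}\oint *\,dG^+
\]
through these curves lies in $\Z[1/d]$. It varies continuously when $E$ is continued along a path of parameters, so it is constant.

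At the basepoint, a ray with $j=0$ is cut out by a graph over $\{|x_0|<2R\}$, and its flux is $1$. Since $G^+\circ H=dG^+$, flux equals mass for all rays. Hence every monodromy is inert.

The remaining assertions follow from the description of the dimension representation.
\end{proof}

From now on $d\geq20$.

\section{Swaps}\label{SEC:swaps}

Given a swap, the \emph{normal form} of a point is obtained by setting all its bits to $0$. A \emph{fiber} is the set of points with a given normal form.

\begin{lemma}\label{LEM:ext}
Let $D>0$. A swap of a subshift $Z\subset\Sigma$ extends to a swap of $\Sigma$ that uses the same local rule at its sites, and has sites only where the $D$-neighborhood is a word of $Z$.
\end{lemma}

\begin{proof}
The subshift $Z$ is the image of an injective block code on pairs (normal form, bits). Replace the subshift of normal forms by a close approximation of finite type. The code remains injective, and flipping a bit has the same local effect. So we may assume that $Z$ is of finite type.

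Now apply the local rule at the sites whose distance from every forbidden word exceeds a large constant. These changes neither create nor destroy forbidden words, so they define a swap.
\end{proof}

A shift-commuting permutation of the points of least period $n$ sends orbit representatives $x_i$ to points $\sigma^{k_i}x_{j(i)}$. Its \emph{gyration number} is $\sum k_i \bmod n$.

\begin{lemma}\label{LEM:orbits}
Let $Y\subset\Sigma$ be defined by finitely many forbidden words, each of which omits the letter $0$ and contains three distinct letters. Let $D>0$. Every permutation of gyration number zero of the points of least period $n$ in $Y$ is induced by a product of switches. These switches fix all points of smaller period, and have sites only where the $D$-neighborhood is a word of $Y$.
\end{lemma}

\begin{proof}
Call two distinct primitive words $ua$ and $ub$ of length $n$ \emph{adjacent} if all their concatenations lie in $Y$. We use the same term for simultaneous rotations of such a pair. A concatenation cannot be parsed in two phases, since otherwise $(ua)^\infty$ or $(ub)^\infty$ would be invariant under the phase difference. So flipping the distinguished letter is a switch of the subshift of concatenations. By Lemma~\ref{LEM:ext}, it extends to a switch that exchanges the two periodic points and fixes all other orbits of period at most $n$.

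The adjacency graph is connected. This is clear for $n=1$. For $n\geq2$, repeatedly replace by $0$ a letter next to a longest cyclic run of zeros, or any letter if there is no zero. Stop when one nonzero letter is left. Then use rotations of
\[
s0^{n-1}\to10^{n-1}\to120^{n-2}\to020^{n-2}\to010^{n-2}.
\]
A spanning tree on the set of orbits gives a copy of the symmetric group. The remaining edges give elements that rotate two orbits by opposite amounts. By connectedness these amounts generate $\Z/n$.
\end{proof}

\section{One-sided Automorphisms}\label{SEC:onesided}

Let $B$ be a set of letters and $W$ a clopen set of points with $x_0\in B$. The sites of $W$ in $x$ are the positions $i$ with $\sigma^ix\in W$. Suppose that changing letters within $B$ at sites never creates or destroys a site. For a permutation $\pi$ of $B$, we then write $\pi_W$ for the automorphism applying $\pi$ at all sites. Switches are the maps $(ab)_W$.

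A \emph{cylinder switch of radius $n$} is a switch for which $W$ prescribes all letters in $[-n,n]\setminus\{0\}$ and distinct sites are more than $n$ apart. If $W$ depends only on $[-n,n]$ and its sites are more than $n$ apart, then $(ab)_W$ is a product of commuting cylinder switches.

We write $g\equiv g'$ if both or neither of $g,g'$ lie in $\cG$. We often use the theorem of Fine and Wilf \cite{FW}: a word of length at least $p+q-1$ with periods $p$ and $q$ has period $\gcd(p,q)$.

A partition of the alphabet is \emph{odd} if each class has odd size at least $7$. The \emph{pattern} of a word is its sequence of classes. Since $d\geq20$, any given letter can be separated from three others, which stay in one class, by an odd partition.

\begin{lemma}\label{LEM:base}
Let $a,b$ lie in one class of an odd partition. A cylinder switch $(ab)_W$ of radius $n$ whose pattern on $[-n,n]$ has no period $\le n$ belongs to $\cG$.
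\end{lemma}

\begin{proof}
\emph{Step 1.} Let $|B'|=3$, and suppose that $W$ does not distinguish the letters of $B'$ at any position. Then $\Alt(B')_W\subset\cG$. Indeed, $W$ is a disjoint union of sets $W^-\cap W^+$, where $W^-$ and $W^+$ are such sets depending on the past and on the future. The commutator of two different transpositions controlled by $W^-$ and $W^+$ is a $3$-cycle controlled by $W^-\cap W^+$.

Let $B$ be a class, and let $V\subset\{x_0\in B\}$ be a \emph{pattern set}, that is, a clopen set depending only on the pattern. Consider the clopen sets $W\subset V$ that are invariant under changes at sites of $V$ and satisfy $\Alt(B)_W\subset\cG$. They form a Boolean algebra $\mathcal B(V)$, because $\Alt(B)$ is perfect.

This algebra contains all pattern sets $V'\subset V$. If $j$ is never a site of $V$ on $V'$, it also contains $V'\cap\{x_j=c\}$. To see this, take a $3$-cycle avoiding $c$ and conjugate by $\Alt(B)_V$.

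\emph{Step 2.} Let $J$ be an interval. Let $V$ be a pattern set that prescribes the pattern on $J$, and suppose that the translates of $J$ to the sites of $V$ are disjoint. By Step~1, we may apply a $3$-cycle at one position of $J$, conditionally on the letters at the other positions. These maps generate all even permutations of the words on $J$ with the given pattern.

A transposition of letters at one position is an odd permutation of these words, as all classes have odd size. So if the pattern of a cylinder is not constant, we can use an interval $J$ of length two to move a controlled transposition one step to the left. When it reaches the left end of the cylinder, it is one-sided. A constant pattern cylinder is the difference of a one-sided cylinder and nonconstant ones.

Hence all transpositions controlled by pattern sets lie in $\cG$. In the situation above, we obtain \emph{all} permutations of the words on $J$.

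\emph{Step 3.} Let $f$ be the condition on letters defining $W$. We may split $W$ by pattern sets. Near a bi-infinite pattern with no period $\le2n$, Step~2 applies. There remain finitely many periodic patterns, with least periods $p\in(n,2n]$.

Fix one of them, and let $V$ be its cylinder on $[0,10p]$. No other pattern in $V$ has a period $\le2p$. By Step~2, for conditions on letters in $(-p,p)\setminus\{0\}$, it does not matter up to $\equiv$ which pattern neighborhood of this point inside $V$ we use. We use the set $V_1$ on which both $0$ and $-p$ are sites of $V$.

Split $V_1\cap f$ into the sets $W_{\alpha\beta}\in\mathcal B(V)$ that prescribe words $\alpha$ on $(-p,0)$ and $\beta$ on $(0,p)$. Let $\alpha\neq\beta$. The pairs $\{i-p,i\}$ at the sites $i$ of $W_{\alpha\beta}$ are then disjoint. Commutators in $\Alt(B\setminus\{c\})$ give $3$-cycles at one member of the pair, conditionally on the letter $c$ at the other. After conjugation, these generate $\Alt(B\times B)$. So we may move the transposition from $0$ to $-p$, where it is one-sided.

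Finally, the product over all $\alpha$, including $\alpha=\beta$, is equivalent to the one-sided switch controlled by $V$ and $\beta$. This settles $W_{\beta\beta}$.
\end{proof}

Fix $a$ and $b$. The \emph{background} of a point is obtained by replacing both letters by $*$.

\begin{lemma}\label{LEM:background}
Let a background have least period $P$. By one-sided switches that read and change only backgrounds, and do not move stars, it can be carried to a background that uses only $*$ and two letters $o,e$, and in which the set of positions of $o$ has least period $P$.
\end{lemma}

\begin{proof}
We may assume that some symbol is not $*$. Work on $\Z/P$. For letters $o,e\neq*$, let $H$ be the stabilizer of the word with $o$ and $e$ identified. A one-sided switch exchanges $o$ and $e$ on any chosen coset $C$ of $H$.

Among all words reachable in this way and all pairs $o,e$, take a character $\psi$ of maximal order in the Fourier support of $\phi=1_o-1_e$. For some $C$, the Fourier support of $\phi1_C$ contains $\psi$, and hence all of $\psi H^\perp$. Each of these characters occurs in $\phi$ or in $\phi-2\phi1_C$. By maximality, $|H^\perp|$ divides the order of $\psi$. This means $\ker\psi\subset H$.

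Suppose $\ker\psi\neq0$. The word has least period $P$, so $1_o$ and $1_e$ are the only indicator functions not invariant under $\ker\psi$. For a third letter $e'$, the character $\psi$ occurs in $1_o-1_{e'}$ or in $1_e-1_{e'}$. The same argument for that pair gives a contradiction.

So $\psi$ is faithful, and one of the two letters, say $o$, has a set of positions of least period $P$. We can now change every other letter to $e$, one position at a time.
\end{proof}

\begin{proposition}\label{PROP:switch}
Every switch belongs to $\cG$.
\end{proposition}

\begin{proof}
Split the switch by background cylinders. Each piece has the form $g(u)$, where $u$ is a background word on $[-j,j]$, and a further condition $f$ reads the letters $a,b$ in $[-n,n]$, with $n\le j$. Call $u$ \emph{easy} if its pattern has no period $\le j$ for some odd partition with $a,b$ in one class. In that case $g(u)\in\cG$ by Lemma~\ref{LEM:base}.

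These patterns determine the background. By Fine--Wilf, a word that is not easy has at most one extension of radius $j+1$ that is not easy. So either $g(u)\in\cG$, or there is a periodic background $x$ with $g(u)\equiv g(x|_R)$ for all $R\ge j$. Here $x|_R$ is the restriction to $[-R,R]$. Let $P$ be the least period of $x$.

Let $\gamma\in\cG$ carry $x$ to a background $y$ as in Lemma~\ref{LEM:background}. It preserves $f$. For some constant $k$, the image of the cylinder $x|_R$ lies between the cylinders $y|_{R+k}$ and $y|_{R-k}$. For large $R$, all its words of radius $R+k$ other than $y|_{R+k}$ are easy. Thus $g(u)\equiv g(y|_R)$ for large $R$.

Moreover, for $j\geq P-1$, every extension of $y|_j$ other than $y|_{j+1}$ is easy, again by Fine--Wilf. We treat three cases in turn.

(i) Suppose $P>n$. Then $g(y|_R)\equiv g(y|_{P-1})$, and $y|_{P-1}$ is easy. Taking $n=0$, we see in particular that every switch controlled by its background lies in $\cG$.

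(ii) Suppose that $P\le n$ and that we started with a cylinder switch of radius $n$. Then $g(y|_R)\equiv g(y|_n)$. This is again a cylinder switch, because an overlap at distance $\le n$ must be at a multiple of $P$. Its word omits some letter $c\neq a,b$.

For the pair $\{a,c\}$, the background of this word has no period $\le n$. By (i), the switch $(ac)$ with this control lies in $\cG$. The same holds for $(bc)$. Occurrences with any of the three central letters are more than $n$ apart, so $(ab)=(ac)(bc)(ac)$. Hence all cylinder switches lie in $\cG$.

(iii) In general, choose letters $c,c'\notin\{a,b\}$ omitted by $y$. \emph{Decode} a point by $c\mapsto a$, $c'\mapsto b$. Fix a large $R_1$, and let $\theta$ apply $(ac)(bc')$ at the sites of $g(y|_{R_1})$ in the decoded point. Then $\theta\in\cG$ by (i).

Let $Z$ be the image under $\theta$ of the set of points with background in the orbit of $y$. It is of finite type, and is defined without distinguishing $c$ from $c'$. For $R\gg R_1$, the conjugate $\theta g(y|_R)\theta$ is a switch $(cc')_W$. For a constant $k$, the set $W$ depends only on $[-R-k,R+k]$. A position carrying $c$ or $c'$ is a site if there is no forbidden word of $Z$ within distance $R+k$, and only if there is none within $R-k$.

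Split $W$ by the position of the nearest forbidden word. The piece with none within $R+k$ lies in $\cG$ by (i). In each other piece, the sites are at least $2R-O(1)$ apart, so (ii) applies.
\end{proof}

To pass from switches to swaps, we insert flags. Give each letter a \emph{label} in $\{0,1,2,3\}$, so that each label is used at least twice. The letters $0,1,2,3$ are their own labels, and the letter $4$ has label $0$. In the rest of this section, patterns refer to partitions into two classes, each containing all labels. These patterns determine the point.

Let $Z$ be a subshift of entropy at most $\log2$. Choose a word $m$ over $\{1,2,3\}$ that uses all three letters, begins and ends with $3$, and is not the label sequence of a word of $Z$. For large $L$ there is an injective code from the words of length $L$ in $Z$ to $\{0,1,2\}^{L-|m|-3}$. We also take $L$ so large that $Z$ has at most $3^l$ words of each length $l\geq L$.

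\begin{lemma}\label{LEM:flag}
Let $F\subset Z$ be clopen and $R\geq L$. Suppose that visits to $F$ are more than $R+L$ apart, and that each point of $F$ has a pattern with no period $\le L$ on $[-R,R]$. Then some element of $\cG$ acts on $Z$ by replacing the word $u$ of length $L$ starting at each visit by $0\,m\,0\,\mathrm{code}(u)\,0$.
\end{lemma}

\begin{proof}
At each visit choose such a partition. First replace $u$ by a word $u'$ with the same pattern and the required labels. If this is done at any subset of the visits, the occurrences of the label word $m$ show where, and the original point can be recovered. So the replacement is a swap of the subshift of these mixed points. Extend it by Lemma~\ref{LEM:ext}.

Split this swap according to $u$, the partition, and the pattern on $[-R,R]$. Occurrences of that pattern are more than $L$ apart. Every pattern-preserving permutation of the words on $[0,L)$ at these occurrences is therefore a product of switches. One such permutation fixes $u$ and sends $u'$ to a word differing from $u$ in one letter. It conjugates the piece to a switch.

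Finally, replace each letter of $u'$ by its label. This is done by switches, again by Lemma~\ref{LEM:ext}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:onesided}]
Let $g$ be a swap changing only the coordinates in $I=[-l,l]$. We may split $g$ by clopen sets of normal forms. By compactness, it suffices to show that each normal form $z$ with a site at $0$ has a neighborhood all of whose clopen subsets give swaps in $\cG$.

\emph{Aperiodic $z$.} Let $x$ be in the fiber of $z$. We find $\gamma\in\cG$ such that $\gamma x$ and $\gamma gx$ differ in only one coordinate. This is enough. Indeed, the property persists on a cylinder around $x$, and finitely many such cylinders cover the fiber. On a small neighborhood of $z$, the sites are much farther apart than the radii of these cylinders. So the swap splits into $\cG$-conjugates of switches.

Say that $p$ \emph{matches at radius $n$} if $x_i=x_{i+p}$ whenever $i,i+p\in[-n,n]\setminus I$. Suppose that for some $n\geq l$ no $p\in[1,n+l]$ matches. Then the letters of $x$ on $[-n,n]\setminus I$ can control arbitrary permutations of the words on $I$. These are products of switches, and one of them is the required $\gamma$.

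Otherwise, consider a word of length $j$ in $x$ that lies far from $I$. A match carries it either to an equal word nearer to $I$, or to a position meeting $I$, where it agrees with $x$ off $I$. So $x$ has $O(j)$ words of length $j$. The subshift $Z$ generated by the fiber then has entropy at most $\log2$.

Apply Lemma~\ref{LEM:flag} with $L>2l+1$. For $F$ take a translate of a small neighborhood of the fiber, defined by normal forms, such that the replaced word covers $I$. Choose the code so that the codes of the two words of $x$ and $gx$ differ in one letter. This gives $\gamma$.

\emph{Periodic $z$.} The subshift $Z$ generated by the fiber has entropy at most $\log2$, and at most $2^n$ orbits of least period $n$. We first carry it into $\{0,\dots,4\}^{\Z}$.

Let $F_0\subset Z$ be the set where some pattern has no period $\le L$ on $[-L,L]$. The greedy proof of Krieger's marker lemma \cite[Lemma~10.1.8]{LM} gives a clopen $F\subset F_0$ with visits more than $10L$ apart, such that each visit to $F_0$ either is near a visit to $F$ or lies deep in a stretch of period $\le10L$. By Fine--Wilf, only finitely many points avoid $F$. Insert flags along $F$ by Lemma~\ref{LEM:flag}, with $R=L$.

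Next apply Lemma~\ref{LEM:orbits} to the shift that avoids the label word $m$. Working in order of increasing period and far from all flags, carry the orbits that avoid $F$ to orbits over $B=\{0,1,2,4\}$. This is possible because there are at least $2^n$ such orbits of least period $n$. Now all letters far from the flags lie in $B$.

Consider the gaps between consecutive words $0m0$. Their lengths $j$ are at least $9L$, and at most $3^{j+L}\le4^j$ words occur as gaps of length $j$. The words that avoid the label word $m$ are connected under changes of one letter, since any letter may be changed to $0$. By Lemma~\ref{LEM:ext}, every permutation of these words, applied to the gaps of length $j$, is induced by switches. So we can recode all gaps up to a large length over $B$.

The same applies to a long prefix and a long suffix of each remaining gap. No occurrence of $m$ can reach into the middle part, because $m$ begins and ends with $3$. We may now assume $Z\subset\{0,\dots,4\}^{\Z}$.

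Identify twenty letters with $\Z/5\times\Z/4$, so that $\{0,\dots,4\}=\Z/5\times0$. Let $\beta:Z\to(\Z/4)^{\Z}$ record the bit at each site and $0$ elsewhere, plus $2$ at the positions of phase zero of $z$. This is an embedding. The maps
\[
(y,0)\mapsto(y,\beta y)\mapsto(0,\beta y)
\]
change one track under the control of the other, so they are induced by switches. After this conjugation, $g$ changes only the coordinate $0$ on the fiber, and hence on a neighborhood of it. Proposition~\ref{PROP:switch} finishes the proof.
\end{proof}

\section{Inert Automorphisms}\label{SEC:inert}

Let $\varphi$ be inert. We first cut it along a marker, which confines the problem to a subshift of smaller entropy. There we represent it by a loop of polynomial matrices. We contract this loop over a ring of power series. Finally we use the spare entropy to turn the contraction into a product of swaps.

\subsection{Cutting}

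\begin{lemma}\label{LEM:cut}
There are $s\in\cS$ and an unbordered word $w$, omitting $0$ and containing three distinct letters, such that $s\varphi$ preserves the occurrences of $w$ and acts on each gap between them separately.
\end{lemma}

\begin{proof}
Let $k$ be a range for $\varphi$ and $\varphi^{-1}$. Take $n$ large and put $h=\lfloor\sqrt n\rfloor$. Place $w$ on $[0,n)$, and let $w'$ be its image on $[k,n-k)$. With positive probability, a random word over the nonzero letters is unbordered, uses three letters, and satisfies the following.
\begin{quote}
$(*)$ No factor of length $\lfloor h/4\rfloor$ occurs twice in $w$, or twice in $w'$, or in both words at positions more than $k$ apart.
\end{quote}
Call the images of occurrences of $w$ \emph{markers}. A marker at $0$ consists of $w'$, a word from a set $E^-$ on $[-k,k)$, and a word from a set $E^+$ on $[n-k,n+k)$. Inertness gives $|E^+|=d^k$. Invariance of the uniform measure then gives $|E^-|=d^k$.

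Let $w''$ agree with $w$ on $[h,n-h)$ and with $w'$ elsewhere. By $(*)$, occurrences of $w'$ and $w''$ overlap in fewer than $h/4$ letters, so exchanging them is a swap. Apply it. Each marker now reads $w$ on $[h,n-h)$.

Its \emph{right zone} $[n-h,n+k)$ carries one of $d^k$ \emph{old} words. We must turn these into the $d^k$ \emph{new} words, which agree with $w$ on $[n-h,n)$. The left zone is similar. Put
\[
m^+=w_{[n-110h,\,n-10h)},\quad m^-=w_{[10h,\,110h)},\quad m_0m_1=w_{[n-41h,\,n-h)},
\]
where $|m_0|=|m_1|=20h$.

\emph{Right zones.} The zone of any occurrence of $m_1$ consists of the next $h+k$ positions. Call the occurrence \emph{free} if $m^-$ does not start between $6h$ and $16h$ positions after its end. Call it \emph{crowded} if the second half of $m_1$ ends between $15h$ and $25h$ positions after its end.

Fix a permutation of zone words that takes old words to new ones. Apply it first after the free crowded occurrences of $m_0m_1$, and then after the free uncrowded occurrences of $m_1$.

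Each of these maps is a product of swaps, because its sites do not depend on the contents of its zones. For the first map, $(*)$ shows that a zone meets no other $m_0m_1$, and no word that decides the status of another site. For the second, an occurrence of $m_1$ meeting the zone would make the site crowded. A zone can meet the crowding word of another occurrence only if its own $m_1$ already crowds that occurrence. By $(*)$, it cannot meet an $m^-$ that decides freeness.

By $(*)$ again, if the zone of an occurrence of $m_1$ meets a marker to which it does not belong, that occurrence is not free. So no marker is damaged, and each marker with free $m_1$ gets a new right zone.

\emph{Joints.} A \emph{joint} is a stretch of length between $15h$ and $25h$, preceded by $m^+$ and followed by $m^-$. By $(*)$, permutations of the words in joints are products of swaps.

Let the two bounding words be placed as for markers at $0$ and $j$. The joint words that fit an old right zone are as many as those that fit a new one, and likewise on the left. The number of words that fit both new zones is $d^{j-n}$ if $j\geq n$, and $0$ otherwise. The number that fit both old zones is the same. This follows from $(*)$ if $j\le n-h/2$, and otherwise from the invariance under $\varphi$ of the measure of $[w]\cap\sigma^{-j}[w]$. So one permutation turns old into new on both sides. Apply it.

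\emph{Left zones.} The left zones that do not lie in a joint are treated by the mirror image of the construction for right zones.

We obtain $s\varphi[w]\subset[w]$. These sets have equal measure, so they are equal. None of the steps carries information across the center of a marker.
\end{proof}

Replace $\varphi$ by $s\varphi$. Let $Y$ be the mixing shift of finite type that avoids $w$. It has entropy $\log\mu<\log d$. Fix $r$ with $1/d<r<1/\mu$.

The series that counts the blocks $wu$, with $u$ a word of $Y$, is
\[
F(t)=\frac{t^{|w|}}{1-dt+t^{|w|}}.
\]
Its denominator is the reciprocal of the zeta function of $Y$. As the fraction is reduced, the class of the set of right-infinite gaps is a cyclic vector of the rational dimension module of $Y$. Since $\varphi$ permutes these gaps, it fixes that class. So $\varphi|_Y$ acts trivially on the dimension module.

We have $F(r)>F(1/d)=1$. Fix a large $a$ and a truncation $F_0$ of $F-4t^a$ with nonnegative coefficients and $F_0(r)>1$. Call a series \emph{$c$-rich up to degree $D$} if its coefficient of $t^j$ is at least $\lfloor cr^{-j}\rfloor$ for all $j\le D$. For some $c_0\in(0,1)$, both $1/(1-F_0)$ and $t^a/(1-F_0)$ are $c_0$-rich in all degrees. Put $\delta=c_0/100$.

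Let $N$ be large. It will depend only on $Y$, $r$ and $\delta$. We may assume that $\varphi$ fixes all points of period at most $N$. To arrange this, first undo its action on the gaps of length at most $N$ by swaps. Then apply Lemma~\ref{LEM:orbits} in order of increasing period. This is possible because an inert automorphism that fixes all points of period less than $n$ has gyration number zero at period $n$, by the sign-gyration compatibility theorem \cite{KR,KRW1}. These changes preserve the conclusion of Lemma~\ref{LEM:cut}.

\subsection{Polynomial matrices}

A \emph{presentation} is a matrix $I-A$, where $A$ has entries in $\Z_{\geq0}[t]$ and $A(0)$ is nilpotent. A term $t^l$ of $A_{ij}$ is an edge of length $l$ from $i$ to $j$. Bi-infinite timed paths form a shift of finite type \cite{BW}.

To \emph{expand} an edge from $i$ to $j\neq i$ is to replace it by its concatenations with the edges leaving $j$. This adds $t^l$ times row $j$ to row $i$, and it induces a conjugacy.

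More generally, a \emph{move} joins two presentations that differ by adding to row $i$ a $\Z[t]$-combination of other rows. In both presentations, repeatedly expand the edges from $i$ to the vertices of the rows used, until all such edges are longer than a large constant. The two results are the same matrix. Matching parallel edges, we get a conjugacy. Column moves are defined in the same way.

\begin{lemma}\label{LEM:wall}
Suppose that an automorphism preserves the visits to a vertex $q$, acts on each excursion from $q$ separately, and is the identity far from these visits. Then it is a product of swaps.
\end{lemma}

\begin{proof}
It permutes the short excursions. On long excursions it permutes initial segments with the same length and endpoint, and likewise final segments. Each transposition of this kind is a swap.
\end{proof}

So the conjugacy of a move is well defined modulo swaps, and a closed path of moves has a \emph{holonomy} in $\Aut/\cS$. The lemma also gives the following rule.
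\begin{quote}
(W) Suppose that no move of a closed path adds a multiple of row $q$ or of column $q$. Suppose that, after this row and column are deleted, the path only goes out and retraces its steps. Then its holonomy is trivial.
\end{quote}

We now construct a loop for $\varphi$. By Williams' decomposition theorem \cite[\S7.1--7.2]{LM}, $\varphi|_Y$ is given by a cycle of primitive matrices $A_s$, $s\in\Z/m$, with
\[
tA_{s-1}=R_sS_s,\qquad tA_s=S_sR_s .
\]
Here $R_s$ and $S_s$ are nonnegative. One of them is constant, and the other is $t$ times a constant matrix. By inserting the steps $(I,tA_0)$ and $(tA_0,I)$, we make $m\geq3$ and make $R_s$ constant for exactly half of the indices.

Let $V_s$ be the vertex set of $A_s$. Let $P_s\subset V_s$ consist of the vertices on cycles of length at most $N$. After passing to higher blocks, we may assume that $P_s$ spans a disjoint union of these cycles, and that $A_0$ is a high block presentation of $Y$.

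On $V=\bigsqcup V_s$, consider the \emph{forward} rows $e_s-R_{s+1}e_{s+1}$ and the \emph{backward} rows $e_s-S_se_{s-1}$, written in blocks. Let $M^{(s)}$ have backward rows in block $s$ and forward rows elsewhere. We pass from $M^{(s)}$ to $M^{(s+1)}$ in two stages.
\begin{enumerate}
\item Change block $s+1$ from forward to backward. Modulo the other rows, the difference is $(S_{s+1}-R_{s+2}\cdots R_{s+m})e_s$. This vanishes in the dimension module $\operatorname{coker}(I-tA_s)$, because $\varphi|_Y$ acts trivially there. So the change consists of moves.
\item Change block $s$ from backward to $e_s-tA_se_s$, and then to forward. These are expansions and inverse expansions.
\end{enumerate}
This gives a closed path $\ell_0$ of row moves, based at $M_0=M^{(1)}$.

Now add a vertex $q$ for the word $w$. Then $\Sigma$ has a presentation
\begin{equation}\label{EQ:ambient}
\begin{pmatrix}1-f&-b\\-M_0\pi^0&M_0\end{pmatrix},\qquad f=F-b\pi^0\geq F_0+4t^a,
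\end{equation}
where the column $\pi^0$ of power series counts the paths to $q$. We arrange that, for every $M$ on $\ell_0$, all entries of $M\pi^0$ are nonzero polynomials with nonnegative coefficients.

Start with the path series $\pi_0$ on $V_0$, and put $\pi_s=S_s\pi_{s-1}$. Modulo polynomials, we have $\pi_{s-1}=R_s\pi_s$, and $\pi_m=\pi_0$ by triviality on the dimension module. Choose large thresholds $\tau_s\in\frac12\Z$ that increase by $\frac12$ along each constant matrix. Delete from $\pi_s$ the terms of degree below $\tau_s$, and halve the term of degree $\tau_s$, if any, rounding down. The resulting vector $\pi^0$ has the required property for forward and backward rows, and hence for all rows on $\ell_0$.

So $\ell_0$ is a loop of presentations of $\Sigma$. Its conjugacy preserves visits to $q$, acts on each excursion separately, and induces $\varphi$ on $Y$. By Lemma~\ref{LEM:wall}, \emph{the holonomy of $\ell_0$ is the class of $\varphi$}.

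\subsection{Contraction over power series}

Let $\cO$ be the localization of $\Z[t]$ at the polynomials with constant term $1$ and no zero in $|t|\le r$. Put $\|\sum a_jt^j\|=\sum|a_j|r^j$. The norm of a matrix is the sum of the norms of its entries. An element of small norm is divisible by a high power of $t$. We freely add new indices, on which all matrices are the identity.

For a row vector $v$ with $v_i=0$, let $x_i(v)$ be the identity matrix with $v$ added to row $i$. These matrices satisfy
\begin{align}
x_i(v)x_i(v')&=x_i(v+v'),\label{EQ:R1}\\
x_j(v)\,x_i(v')\,x_j(v)^{-1}&=x_i\big(v'x_j(v)^{-1}\big)\qquad(j\neq i,\ v_i=0).\label{EQ:R2}
\end{align}
These relations are equivalent to the Steinberg relations. Applied to a matrix, they give triangles and squares of row operations. We call these, and their edges and vertices, \emph{cells}.

A matrix $I-A$ over $\cO$ is \emph{positive} if $A$ has nonnegative coefficients and $A(r)$ has spectral radius less than $1$. A \emph{weight} for $M$ is a column $\pi$ of integer power series of finite norm such that $M\pi$ has nonnegative coefficients and no zero entry.

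A cell is \emph{positive} if its matrices are positive and have a common weight. A cell is \emph{small} if its matrices have the form $\Delta\oplus M'$, with one positive diagonal matrix $\Delta$ and with $\|M'-I\|\le\delta$.

\begin{proposition}\label{PROP:contract}
If $N$ is large enough, $\ell_0$ can be contracted over $\cO$ through positive cells and small cells.
\end{proposition}

\begin{proof}
\emph{Step 1: elimination.} To \emph{clear} a set $J$ from a row $i\notin J$ is to add a combination of the rows in $J$ so that the entries of row $i$ in the columns $J$ vanish. For a positive matrix, the coefficients of this combination are nonnegative. So clearing preserves positivity and weights.

Fix an order of the indices. Consider a closed path of positive edges, each adding earlier rows to a later row. Such a \emph{triangular} loop is contractible. Indeed, clear all earlier indices from the last row at every vertex. The result is the same row at every vertex, and \eqref{EQ:R1}, \eqref{EQ:R2} supply the homotopy. Then repeat with the preceding row.

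An order gives a path from a positive matrix to a diagonal one: clear the earlier indices from each row, and then the later ones. We call the diagonal entries \emph{pivots}. By the previous paragraph, these paths are compatible up to homotopy with the edges that are triangular for the order.

Let two orders differ by transposing neighbors $i,j$. Both paths may be routed through the matrix that is diagonal apart from one block
\[
\begin{pmatrix}1-\alpha&-\beta\\-\gamma&1-\alpha'\end{pmatrix}
\]
on $\{i,j\}$, since each rerouting is a triangular loop. So the two paths differ by an \emph{exchange}, which diagonalizes this block in the two possible ways. If $\beta\gamma=0$, the exchange is a triangular loop and we discard it.

It also follows that the exchanges along any closed sequence of orders of one matrix form a contractible loop. We call this the \emph{hexagon rule}.

Every edge of $\ell_0$ is triangular for some order of the blocks $V_s$. Hence $\ell_0$ is homotopic to a product of exchanges. The nontrivial ones come from reversing the order of $V_{s-1}$ and $V_s$ in the bipartite graph of $R_s,S_s$. Put $Q_s=V_s\setminus P_s$, and carry out this reversal through the orders
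\[
P_sQ_sP_{s-1}Q_{s-1},\quad P_sP_{s-1}Q_sQ_{s-1},\quad P_{s-1}P_sQ_{s-1}Q_s,\quad P_{s-1}Q_{s-1}P_sQ_s .
\]
The first passage is trivial, because no closed path inside $V_s\cup P_{s-1}$ meets $Q_s$. So is the last, by symmetry. Exchanges on disjoint indices commute. We obtain the product of a loop on the indices $\bigcup P_s$ and a loop on the indices $\bigcup Q_s$.

\emph{Step 2: short orbits.} Call an exchange with $\alpha=\alpha'=0$ a \emph{transfer} $(\beta,\gamma)$. It moves the pivot $1-\beta\gamma$ from one index to the other. By the hexagon rule, the three transfers arising from a $3$-cycle form a contractible triangle.

Fix an orbit of period $n\le N$. Since $\varphi$ fixes it pointwise, its vertices in all the $P_s$ have consistent phases in $\Z/n$. The first loop moves the pivot $1-t^n$ among these vertices by transfers $(t^j,t^{n-j})$, where $j$ is the phase difference.

In each such $2$-cycle, insert a new vertex $*$ as the last vertex of phase zero. The distance from $*$ to a vertex $i$ then lies in $[1,n]$ and depends only on $i$. The resulting triangles form a cone over the loop of this orbit. So the first loop is contractible.

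\emph{Step 3: balancing.} At every stage of the second loop, the product of the inverse pivots is the factor $\zeta_{>N}$ of the zeta function of $Y$ that counts orbits longer than $N$. Put $\varepsilon=\|\zeta_{>N}-1\|$. It tends to $0$ as $N\to\infty$. By positivity, the diagonal matrices on $\bigcup Q_s$ are within $\varepsilon$ of $I$. Every exchange satisfies $\|\alpha\|,\|\alpha'\|,\|\beta\|\,\|\gamma\|\le\varepsilon$.

Suppose that $\|\beta\|<r\|\gamma\|$, where $\beta$ leads from $i$ to $j$. Insert a new vertex $j'$ one unit of time before $j$ on all edges entering $j$. By the hexagon rule, the exchange is homotopic to the exchange with entries $\beta/t$ and $t\gamma$, composed with two transfers $(t,u/t)$, where $\|u\|\le\varepsilon$. Repeating this, or its mirror image, makes $\|\beta\|$ and $\|\gamma\|$ both $O(\sqrt\varepsilon)$.

A triangle then replaces each transfer $(t,u/t)$ by the transfers $(t^k,u/t^k)$ and $(t^{k+1},u/t^{k+1})$, where $r^k\asymp\sqrt\varepsilon$. We obtain a loop $\ell_1=E_p\cdots E_1$ of exchanges between diagonal matrices $D_0,\dots,D_p=D_0$. It stays within $O(\sqrt\varepsilon)$ of $I$, apart from the fixed diagonal block on $\bigcup P_s$. The constants depend only on $r$.

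\emph{Step 4: three indices.} The class of $\ell_0$ lies in $K_2(\Z[t])=K_2(\Z)$ \cite{Q}. It is zero, since all letters of $\ell_1$ vanish at $t=0$. So $\ell_1$ is trivial in the Steinberg group $\St(\cO)$.

Take a new index $0$. For a pivot $u$, let $h_i(u)$ be the word of a balanced transfer from $0$ to $i$. Its product is diagonal, with $u$ at $i$ and $u^{-1}$ at $0$. Put $H(D)=\prod_ih_i(D_{ii})$. Then $\ell_1$ is conjugate to the product of the loops $H(D_s)^{-1}E_sH(D_{s-1})$.

Reorder the factors $h_i$. Each of these loops becomes a product of conjugates of commutators $[h_i,h_j]$ and of one further loop on three indices. All these words are small in the sense of the appendix. By Step~1 there, the conjugations can be removed.

Relabeling indices acts trivially on $K_2$. By Theorem~\ref{THM:small} with six indices, each of our loops is therefore homotopic, through small words, to its copy on three fixed indices. The product of the copies is a small word that is trivial in $\St(\cO)$. Theorem~\ref{THM:small} contracts it. For large $N$, all cells used are small.
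\end{proof}

\subsection{Lifting the contraction}

\begin{proof}[Proof of Theorem~\ref{THM:fog}]
Fix the finite contraction given by Proposition~\ref{PROP:contract}. We show that $\ell_0$ has trivial holonomy.

\emph{Step 1: polynomials.} We claim that for every $\theta>0$ there is a contraction of $\ell_0$ over $\Z[t]$ in which the matrices of each cell are within $\theta$ of those of a single cell of the given contraction. The index set does not depend on $\theta$.

The given contraction is a sequence of words $w_0=\ell_0,w_1,\dots,w_p=\emptyset$, each obtained from the previous one by a relation. Approximate all letters closely by polynomial letters, giving words $\tilde w_j$. Each approximated relation holds up to one letter of arbitrarily small norm. By Step~1 of the appendix, that letter can be pushed back to the basepoint, where it becomes an arbitrarily small word.

By induction, $\ell_0$ is homotopic to $\tilde w_je_j$ with $e_j$ arbitrarily small. Finally, Theorem~\ref{THM:small} over $\Z[t]$ contracts $e_p$. This proves the claim.

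Enlarge $V$ to this index set, and give each new vertex one long edge to $q$. We may assume that all entries of $\pi^0$ have norm at most $1$.

\emph{Step 2: a reservoir.} We now change \eqref{EQ:ambient} outside the rows $V$. By (W), such changes do not affect the holonomy of $\ell_0$.

First expand the edges in $b$ up to a large length $l$. By the Perron--Frobenius theorem, for a fixed large $l'$ and all large $l$, the resulting row contains the corresponding expansion of one edge of length $l'$ to each vertex of $V$. Undo those expansions. Since $\mu r<1$, we obtain $\|b\|\le1/10$ with no zero entry in $b$.

Next replace $q$ by five vertices $0,\dots,4$, with rows
\begin{gather*}
e_0-(f-4t^a)e_0-t^a(e_1+e_2+e_3)-e_4,\\
e_\nu-e_0\quad(\nu=1,2,3),\qquad e_4-t^ae_0-b .
\end{gather*}
The edges from $V$ to $q$ now end at $1$. This only subdivides edges. We call $1,2,3$ the \emph{ports}.

In the rows of the ports, expand the edges to $0$ up to length $D$. Their entries in the columns $1,\dots,4$ become $c_0$-rich up to degree $D$. Then add $\beta$ times row $4$ to each of these rows, where $\beta=\sum_{j\le D'}\lfloor c_0r^{-j}/2\rfloor t^j$. Finally, expand the edges to $0$ in row $4$.

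The entries $\beta b$ from a port to $V$ are $c_1$-rich up to degree $D'$, with $c_1>0$ independent of $D'$ and $D$. We shall choose $\theta$ small, then $D'$ large, and then $D$ larger still.

\emph{Step 3: settings.} To each cell of the contraction over $\cO$ we attach a \emph{setting} $(\pi,b')$.
\begin{itemize}
\item For a positive cell, $b'=0$, and $\pi$ is a common weight. We multiply it by a power of $t$ so that its entries have norm at most $1$.
\item For a small cell, let $C$ be the sum over its vertices of the coefficientwise absolute values of $M'-I$. Put $\pi=(I-C)^{-1}\mathbf1$ and $b'=\mathbf1^{T}C$. On the block $\Delta$, proceed as for a positive cell.
\end{itemize}
There is also the setting \emph{off}, namely $(0,0)$. Port $1$ is in addition allowed the exact setting $(\pi^0,0)$ along $\ell_0$.

A port $\nu$ is given a setting by two operations. Adding a combination of the columns $V$ to column $\nu$ changes the edges from $V$ to $\nu$ into $M\tilde\pi$. Here $\tilde\pi$ can be any polynomial vector, plus $\pi^0$ if $\nu=1$. Adding a combination of the rows $V$ to row $\nu$ changes the edges from $\nu$ to $V$ into $\beta b+vM_0$, with $v$ any polynomial vector.

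For each port and each setting, fix such $\tilde\pi$ and $v$, with $\tilde\pi$ and $vM_0$ within $\theta$ of $\pi$ and $b'$. We take them exact when possible.

These operations change the coefficient of $t^j$ in an entry among the vertices $1,\dots,4$ by at most $(2c_0\|b\|+10\delta)r^{-j}$. So the five new rows always have nonnegative edge counts.

A \emph{state} is a vertex $M$ of the polynomial contraction together with a setting for each port. Each setting is off or belongs to a cell containing the matrix that $M$ approximates, and not all are off.

Each state can be turned into a presentation, using any port $\nu$ that is on. For $i\in V$, let $t^{j_i}$ be the lowest monomial among the edges from $i$ to $\nu$. Its coefficient is positive, $j_i$ is bounded independently of $\theta$, and $j_i=0$ on the block $M'$ of a small cell. Add $t^{j_i}$ times row $\nu$ to row $i$.

The vector $b'$ then cancels the negative coefficients coming from a small cell. All other negative coefficients have total norm $O(\theta)$. For small $\theta$, they are covered by the rich entries of row $\nu$.

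\emph{Step 4: coherence.} Two presentations obtained from one state by adding rows of ports to the rows $V$ are joined by moves, one row at a time. By (W), the resulting conjugacy is canonical modulo swaps.

For fixed settings, an edge of the polynomial contraction changes one row, so it gives a move. By (W), this move is compatible with the preceding identifications. The cells \eqref{EQ:R1} and \eqref{EQ:R2} have trivial holonomy, by (W) with $q=i$.

If another port is on, we use that port to form the presentations. Then turning port $\nu$ on or off consists of a move in row $\nu$ and a move in column $\nu$. Apply (W) with $q=\nu$. It shows that this change does not depend on which other port is used. It commutes with the edges of the contraction. It also commutes with changing a second port while the third is on.

At a fixed vertex, the states, these changes and these squares form the cubical subdivision of the join of three nonempty discrete sets. This space is simply connected. So all states at a vertex are canonically identified. The states available at both ends of an edge form a connected set, so the edge has a well-defined conjugacy modulo swaps. Each cell has one state available at all its vertices, so its holonomy is trivial.

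Hence the holonomy around the boundary is trivial. We may compute it with the exact setting on port $1$ and the other ports off. It is then the holonomy of $\ell_0$. Therefore $\varphi\in\cS$.
\end{proof}

\appendix
\section*{Small Loops in Steinberg Groups}

Let $\Lambda$ be $\Z[t]$ or $\cO$. For an ideal $J$, let $\St_n(J)$ be the group with generators $x_{ij}(a)$, $a\in J$, and the Steinberg relations. A word in these letters is \emph{$\varepsilon$-small} if all its partial products are within $\varepsilon$ of $I$. It is a \emph{loop} if its product is $I$.

\begin{theorem}\label{THM:small}
For each $n$ there is $n'$ with the following property. For every $\delta>0$ there is $\varepsilon>0$ such that every $\varepsilon$-small word on $n$ indices that is trivial in $\St(\Lambda)$ can be reduced to the empty word by Steinberg relations, through $\delta$-small words on $n'$ indices.
\end{theorem}

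\begin{proof}
\emph{Step 1: conjugation.} Take a spare index $*$. For a column $u$ and a row $v$, put $x_*(u)=\prod_i x_{i*}(u_i)$ and $y_*(v)=\prod_j x_{*j}(v_j)$. If a word $w$ avoids $*$ and has product $W$, the relations give, one letter at a time,
\[
w\,x_*(u)=x_*(Wu)\,w,\qquad w\,y_*(v)=y_*(vW^{-1})\,w .
\]
A letter of small norm $\eta$ is a commutator $[x_*(u),y_*(v)]$ with $vu=0$ and $\|u\|,\|v\|=O(\sqrt\eta)$.

This has three consequences. A very small letter can be pushed through a fixed word. A small loop commutes with a small word through small words, uniformly in the number of indices. The conjugate of a small letter by a matrix near $I$ is the product of a small word.

\emph{Step 2: vanishing.} Assume $n\geq5$, and fix $k$. We claim that there is $k'$ such that every word on $n$ indices with letters in $t^{k'}\Lambda$ that is trivial in $\St(\Lambda)$ is trivial in $\St_{n+2}(t^k\Lambda)$.

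The relative group $K_3(\Z[t]/t^m,(t))$ is free abelian \cite{AGH}. Rationally it is the relative $HC_2$ of $\mathbb{Q}[t]/t^m$ \cite{Go}, which lies in the weights $m+1,\dots,2m-1$. So the map from level $2m$ to level $m$ is zero. By the exact sequence of an ideal, the kernel of $K_2(\Lambda,t^{2m}\Lambda)\to K_2(\Lambda)$ dies in $K_2(\Lambda,t^m\Lambda)$.

Put $J=t^{3k}\Lambda$ and $\Lambda'=\Z+J$. This ring is Noetherian of dimension at most $2$. By pro-excision \cite{GH,Mo}, the map $\{K_2(\Lambda',J^m)\}_m\to\{K_2(\Lambda,J^m)\}_m$ is an isomorphism of pro-groups. So for large $k'$ our word is trivial in $K_2(\Lambda')$. Since $n\geq\dim\Lambda'+3$, it is trivial in $\St_n(\Lambda')$ by injective stability \cite{vdK}.

It remains to remove the integer letters. We use transvections in the manner of Suslin, van der Kallen and Tulenbaev. Take two spare indices $*$ and $\circ$. Let $u,v,b$ have entries in $t^k\Lambda$, with $vu=0$. Conjugating $[x_{\circ*}(b),y_*(v)]=y_\circ(bv)$ by $x_\circ(u)$ gives
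\[
[x_\circ(u),y_\circ(bv)]=[x_*(ub),y_*(v)].
\]
For $u$ over $\Lambda$ and $v$ over $J$ with $vu=0$, put $X(u,v)=[x_*(t^{2k}u),y_*(v/t^{2k})]$. By the identity above, $X(ub,v)=X(u,bv)$ for $b\in\Lambda$, and $X(u,v)$ can be written without $*$. By Step~1, it therefore acts by conjugation on $x_*$, $y_*$ and $X$ through the matrix $I+uv$. It follows that $X$ is additive in each variable.

For $z\in\Z$ and $a\in J$, send $x_{ij}(z+a)$ to the pair consisting of the function $g\mapsto X(ge_i,ae_j^{T}g^{-1})$ and the matrix $x_{ij}(z)$. The three properties just proved give the Steinberg relations. So we have a homomorphism
\[
\St_n(\Lambda')\to\operatorname{Map}\big(SL_n(\Z),\St_{n+2}(t^k\Lambda)\big)\rtimes SL_n(\Z).
\]
Evaluating at $g=I$ proves the claim.

\emph{Step 3: small matrices have small words.} Replace $n$ by $n+2$. Take $\eta$ small and $k$ with $r^k\le\eta$. Below, ``small'' means bounded by a quantity that tends to $0$ with $\eta$.

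Let $E$ be the image of $\St_n(t^k\Lambda)$ in $SL_n(\Lambda)$. Let $G\supset E$ be the group of matrices of determinant one whose entries are \emph{real} power series of finite norm, with off-diagonal entries divisible by $t^k$ and diagonal entries $\equiv1\bmod t^{2k}$. We measure distance by $\|gh^{-1}-I\|$. The homomorphisms $g(t)\mapsto g(st)$, $0\le s\le1$, contract $G$ to $I$ and do not increase distances.

By Gaussian elimination, an element of $G$ within $O(\eta)$ of $I$ is a product of boundedly many elementary matrices with small entries divisible by $t^k$. Rounding these entries to $t^k\Z[t]$ costs $O(r^k)$. So any sequence in $G$ that starts at $I$ and has steps $O(\eta)$ can be shadowed within $O(\eta)$ by a sequence in $E$ whose steps are small words.

Let $U\in E$ be within $O(\eta)$ of $I$. Write it as a word with letters of norm at most $\eta$, and let $U_i$ be the partial products. For a large $m$ and $0\le j\le m$, shadow the sequence $U_i(jt/m)$ by $P_{j,i}\in E$, with $P_{m,i}=U_i$ and $P_{0,i}=I$.

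The matrices $P_{j,i}P_{j-1,i}^{-1}$ stay near $I$. As $i$ increases, they are multiplied by small words on both sides. By Step~1, the right multiplications can be replaced by left ones. So the last of these matrices is the product of a small word on $n+1$ indices.

The endpoints of all the sequences are near $I$. Concatenating over $j$, we get a small word $\omega(U)$ with product $U$. If $U$ is the identity or a single letter, we take $\omega(U)$ to be the empty word or that letter.

\emph{Step 4: a cocycle.} Consider loops modulo homotopy through $\delta$-small words on $n+2$ indices. If $\eta$ is small enough, the small loops on $n+1$ indices generate an abelian group $\Pi$, and conjugation by small words acts trivially on it.

For $U_0,U_1,U_2\in E$ at mutual distance $O(\eta)$, let $c(U_0,U_1,U_2)\in\Pi$ be the class of
\[
\omega(U_2U_0^{-1})^{-1}\,\omega(U_2U_1^{-1})\,\omega(U_1U_0^{-1}).
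\]
Then $c$ is a $2$-cocycle on the complex of ordered simplices of diameter $O(\eta)$ in $E$. An $O(\eta)$-small loop, started at any point of $E$, bounds the fan of triangles from that point. The value of $c$ on this fan is the class of the loop.

Now let $w$ be as in the theorem, with $\varepsilon\ll\eta$ so small that Step~2 applies. Then $w$ is a consequence of the relations of $\St_n(t^k\Lambda)$. By splitting letters into monomials and very small tails, we may use only relations whose letters have norm at most $\eta$.

The fan of $w$, minus the fans of these relators, is a $2$-cycle on which $c$ takes the value $[w]$. Apply $g(t)\mapsto g(st)$ to its vertices, decreasing $s$ from $1$ to $0$ in small steps. At each step replace every vertex by a nearby point of $E$. The prisms between consecutive stages show that the cycle is homologous to one supported at $I$, where $c$ vanishes. Hence $[w]=0$.
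\end{proof}

\end{document}
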